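# Smooth Fano threefolds are separably rationally connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth Fano threefold over an algebraically closed field of any characteristic p > 0 contains a very free rational curve. This answers Kollár's question in dimension three. By an example of Waldron and Witaszek, the statement is false in dimension four.

## 1. Introduction

A nonconstant map f: P¹ → X is *free* if f\*T_X is globally generated, and *very free* if f\*T_X is ample. A smooth projective variety is *separably rationally connected* (SRC) if and only if it has a very free curve. Kollár asked whether every smooth Fano variety in characteristic p is SRC [Ko, IV.1.10.1]; see the survey [LT]. The best previous results known to me are the following.

- General Fano complete intersections are SRC (Chen–Zhu [CZ], Tian [Ti]).
- Arbitrary smooth Fano complete intersections are SRC under lower bounds on p in terms of the degrees (Starr–Tian–Zong [STZ], Starr–Tian [ST]).
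- In small characteristic there are results for cubics and for some individual varieties, such as the Fermat quartic threefold for p = 3 (Conduché). See [Ch], which also shows that free curves of low degree need not exist.
- Kawakami and Tanaka proved that Fano threefolds have no nonzero global differential forms of positive degree, and that prime Fano threefolds of genus at least 7 are rational or birational to a smooth cubic [KT1, KT2].
- Waldron and Witaszek constructed a smooth Fano fourfold in characteristic 2 with no free curve [WW].

**Theorem.** *Every smooth Fano threefold over an algebraically closed field of characteristic p > 0 is separably rationally connected.*

There is no genericity assumption and no restriction on p. Thus four is the smallest dimension of a counterexample to Kollár's question. The main new cases are the prime Fano threefolds of genus at most 6, including all smooth quartics and sextic double solids in characteristics 2, 3 and 5.

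**Method.** Kawakami and Tanaka [KT1] kill the obstructions to deforming X by showing that a family of Calabi–Yau subvarieties of X, its anticanonical K3 surfaces, cannot be constant. They prove this using members with double points. Our treatment of the obstructions to deforming *rational curves* in X is loosely analogous.

Our Calabi–Yau subvarieties are pointed curves of genus one. We show that they vary nontrivially along a rational curve. In the hardest case we do this on an anticanonical K3 surface with a double point, a setting suggested by [KT1]. The variation gives a point of infinite order on an elliptic curve over k(t), and a height argument (Proposition 3.1) turns its multiples into free curves. Several of the genus one fibrations below were used to study rational points by Harris–Tschinkel and Bogomolov–Tschinkel [HT, BT].

## 2. Results used

**(F1)** A smooth projective variety has a free curve if and only if it is separably uniruled. Being SRC is birationally invariant and open in smooth projective families. Fano varieties are uniruled. See [Ko, Chapter IV].

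By spreading out and openness, **we assume from now on that k is the algebraic closure of F_p.**

**(F2)** For a Fano threefold X, H⁰(Ω^i_X) = 0 for i > 0. Also H^j(Ω^i_X(−A)) = 0 for A ample and i + j < 3 [KT1, KT2, Theorems B and D].

**(F3)** Suppose X has Picard number one. Then Pic X = ZH, with H ample and effective, and −K_X = rH. By [Me, Ta] and [KT1, 4.1, 5.4–5.6, 6.6], the possibilities are as follows.

- If r ≥ 3, then X is P³ or a quadric.
- If r = 2, then X is a sextic in P(1,1,1,2,3), or a quartic in P(1,1,1,1,2), or H is very ample.
- If r = 1, write H³ = 2g − 2.
  - For g = 2, X is a sextic in P(1,1,1,1,3).
  - For g = 3, X is a quartic or a double cover of a smooth quadric threefold.
  - For g = 4 or 5, X is a complete intersection of type (2,3) or (2,2,2).
  - For g = 6, X is a section of the cone over Gr(2,5) by three hyperplanes and a quadric. It is either a (1,1,2) section of Gr(2,5), or a separable double cover of a smooth linear section V₅ of Gr(2,5).
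  - For g ≥ 7, X is rational or birational to a smooth cubic threefold.
  - If H is very ample, then X contains a line.

**(F4)** A smooth projective separably uniruled variety of Picard number one with stable tangent bundle is SRC [Ti, Theorem 5].

When r = 1, T_X is stable. Indeed, a destabilizing quotient would have determinant O(j) with j ≤ 0, contrary to (F2). *So for r = 1 it suffices to find a free curve.* Since T_X = Ω²_X(r), (F2) also gives

(2.1) Hom(O(j), T_X) = 0 for j ≥ r.

**(F5)** There is an integer N > 0 killing every torsion point of every nonconstant elliptic curve over k(t). For nonisotrivial curves see [Ul, Lecture 1, §7]. On a nontrivial twist of a constant curve, torsion points are fixed by a nontrivial automorphism, so they have order at most 4.

**(F6)** A vector bundle on a genus one curve is ample if, geometrically, all its nonzero quotient bundles have positive degree [Ha].

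**(F7)** In a given number of variables, all smooth forms Σ x_i λ_i^p, with λ_i linear, are equivalent under linear changes of coordinates [Be].

## 3. Free curves from points of large height

Let X be smooth and projective, and put K = k(t). For f: P¹ → X set

W(f) = H⁰(P¹, f\*Ω_X(−∞)).

We view this as a subspace of the generic fibre of f\*Ω_X. A nonconstant f is free if and only if W(f) = 0.

An *admissible curve* is a smooth genus one curve F over K, with a point P ∈ F(K) and a generically unramified map u: F → X_K, such that:

1. the normal sheaf u\*T_X/T_F is generically generated by global sections;
2. A = Jac(F) has a K-point Q of infinite order.

Define α: A → X_K by α(a) = u(P + pa), and put Ξ = H⁰(A, α\*Ω_X). For R ∈ A(K), the point α(R) defines a morphism f_R: P¹ → X.

**Proposition 3.1.** *Let Σ ⊂ P¹(k) be finite. For infinitely many n, the map f_{nQ} is nonconstant, agrees with f₀ on Σ, and satisfies*

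W(f_{nQ}) = { ξ(nQ) : ξ ∈ Ξ, ξ(0) ∈ W(f₀) }.

*Proof.* Multiplication by p kills H¹(A, O). So the sections of the normal sheaf lift after pullback, and V = α\*T_X is generically generated by global sections. It follows that any nonzero map V → O splits. Write V = V⁺ ⊕ O^c with Hom(V⁺, O) = 0. Geometrically, each nonzero quotient bundle of V⁺ is generically generated and nontrivial, so it has positive degree. Hence V⁺ is ample. At each point of A, the space Ξ spans the annihilator of V⁺.

Descend all the data to K₀ = F_q(t). The spaces in question commute with extension of the constant field. Recall Northcott's theorem: a projective K₀-variety has only finitely many K₀-points of bounded ample height. It implies that f_{nQ} is nonconstant for almost all n.

*Step 1: for all but finitely many R ∈ A(K₀), the space W(f_R) annihilates V⁺.*

Choose a projective model 𝒜 → P¹ of A on which α extends to a morphism and V⁺ extends to a subbundle 𝒱 of α\*T_X. Suppose that an element of W(f_R), defined over F_q, is nonzero on V⁺. It gives a nonzero map R\*𝒱 → O(−1), and hence a line bundle quotient of R\*𝒱 of negative degree. This is a K₀-point of P(V⁺) above R whose height with respect to O(1) is negative. Since O(1) is ample, there are only finitely many such points.

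*Step 2: local conditions.*

For a place ν of K₀, with completion K_ν and valuation ring O_ν, put

Λ_{R,ν} = { ξ ∈ Ξ ⊗ K_ν : ξ(R) ∈ f_R\*Ω_X ⊗ O_ν }.

Over a dense open subset of P¹, a basis of Ξ extends to everywhere independent sections on 𝒜. At the places in this subset, Λ_{R,ν} does not depend on R.

Let ν be any place. If R ∈ A(K_ν) is close to 0, then α(R), α(0) ∈ X(O_ν) have the same reduction. In a trivialization of Ω_X near that reduction, ξ ↦ ξ(R) is given by an injective matrix depending continuously on R. Hence Λ_{R,ν} = Λ_{0,ν} for R close enough to 0. The group A(K_ν) is profinite, so nQ is close to 0 whenever n is sufficiently divisible.

Apply this at the finitely many remaining places and at Σ. For sufficiently divisible n, the maps f_{nQ} and f₀ agree on Σ, and Λ_{nQ,ν} = Λ_{0,ν} for every ν. Thus ξ(nQ) ∈ W(f_{nQ}) if and only if ξ(0) ∈ W(f₀). Step 1 completes the proof. ∎

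**Corollary 3.2.** *If X has an admissible curve such that u(P) is a constant point of X(k), then X has a free curve.*

*Proof.* The map f₀ is constant, so W(f₀) = 0. ∎

## 4. Families of genus one curves

Let Y → B be a smooth projective family of genus one curves over a smooth variety. Let u: Y → X be dominant and separable, and suppose that it embeds the fibres as curves of degree d for an ample divisor H. After shrinking B, the normal bundle of every fibre is generically generated by global sections.

For y in a fibre F, put D(y) = [dy − H|_F] ∈ Jac(F). Define

φ(y) = y + pD(y), m(y) = (Jac(F), D(y)).

The map φ: Y → Y is étale of degree (1 + pd)². The map m is defined where D ≠ 0 and takes values in the coarse moduli surface M_{1,2}. It is nonconstant on fibres. Since D∘φ = (1 + pd)D, the map m∘φ factors rationally through m.

**Lemma 4.1.** *Let P: P¹ ⇢ Y be a rational curve along which ND is not identically zero and m is nonconstant. Then the fibre through P ∈ Y(K) is admissible.*

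*Proof.* If its Jacobian were constant, the point D(P) would be constant too, and so would m∘P. Hence the Jacobian is nonconstant, and D(P) has infinite order by (F5). ∎

For a field k ⊂ L ⊂ k(Y), let 𝒟_L ⊂ Ω_Y be the saturated subsheaf generically spanned by dL. Its rank is at most the transcendence degree of L. If L ≠ k is algebraically closed in k(Y), the rank is positive, because L then contains an element that is not a p-th power in k(Y).

**Lemma 4.2.** *If φ\*L ⊂ L, then det 𝒟_L has degree zero on the fibres.*

*Proof.* As φ is étale, φ\*𝒟_L = 𝒟_L. Pullback multiplies the fibre degree by (1 + pd)². ∎

**Proposition 4.3.** *Let X be a Fano threefold of Picard number one. Suppose that there is a family as above in which Y is open in a Zariski locally trivial projective bundle over X. Then X has a free curve.*

*Proof.* Let L be the algebraic closure in k(Y) of the function field of the image of m. It is stable under φ\*, and 𝒟_L has rank 1 or 2.

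Suppose m is constant on the general fibres of u. Then L ⊂ k(X). Since u is smooth, 𝒟_L = u\*𝒟 for a saturated subsheaf 𝒟 ⊂ Ω_X. By Lemma 4.2, det 𝒟 is trivial. This gives a nonzero global 1-form or 2-form, contrary to (F2).

So Lemma 4.1 applies to a general line in a general fibre of u. Now use Corollary 3.2. ∎

**Lemma 4.4.** *Let F be a regular projective curve of arithmetic genus one over a field κ of characteristic p, with H⁰(O_F) = κ. Suppose the degrees of its divisors form the group dZ, where d ≥ 2 and p ∤ d. Then F is smooth.*

*Proof.* The curve is geometrically irreducible. Its geometric multiplicity is a power of p dividing d, so it is geometrically integral. A geometric singular point would be unique. It would give a closed point whose degree is both a power of p and a multiple of d, which is impossible. ∎

## 5. Double quadrics and genera 4, 5, 6

We find a free curve in each case.

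### Double quadrics and genus 4

If g = 4, the quadric containing X is smooth along X. So it is either smooth or a cone over a smooth quadric threefold Q³.

In the cone case and in the double quadric case, X is a divisor in the total space of O_{Q³}(j), with j = 1 or 2, and π: X → Q³ is finite. The map π is separable, since otherwise the vertical tangent bundle O(j) would contradict (2.1). Its differential has rank at least 2 everywhere.

The preimage of a line is singular only if the line is tangent to the plane Im(dπ_x) at some ramification point x. Each such x gives at most two lines, while Q³ has a three-dimensional family of lines. So the preimage of a general line is a smooth genus one curve. Apply Proposition 4.3 to the P¹-bundle of pairs (x, line through π(x)).

Now suppose that X lies on the smooth quadric Gr(2,4), with tautological bundles 𝒮 and 𝒬. One family of planes, parametrized by P³, gives a P¹-bundle over X fibred in plane cubics. If one of these cubics is singular at x, then the conormal vector of X in (𝒮 ⊗ 𝒬^∨)_x has rank one, and it determines the plane.

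If every cubic were singular, this vector would therefore have rank one at every x. Then 𝒮^∨|_X would have a line subbundle O(a), giving 3 = c₂(𝒮^∨)·H = 6a(1 − a). This is impossible, so Proposition 4.3 applies.

### Genus 6, p odd

Let 𝒮 be the pullback of the tautological bundle of Gr(2,5). The zero loci of the sections in the standard five-dimensional generating space of 𝒮^∨ form a P²-bundle over X, fibred over P⁴. The generic fibre is regular. It is cut out of a linear section of the cone over Gr(2,4) by a quadric, so it is a (2,2) curve in P³.

The Picard group of the bundle is generated by H and O_{P⁴}(1). Lemma 4.4 with d = 4 shows that the generic fibre is smooth, and Proposition 4.3 applies.

### Genus 6, p = 2

Let x ∈ X(k(X)) be the generic point, and let κ be the separable closure of k(X). It suffices to find a nonconstant map P¹_κ → X_κ sending a κ-point to x, because it spreads out to a separable uniruling.

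Suppose X is a double cover of V₅. The lines of Gr(2,5) through a point form a Segre variety of degree 3 in P⁵. Intersecting with the projectivized tangent space of V₅ gives a zero-cycle of degree 3, and hence a point of odd degree. So V₅ contains a κ-line through the image of x. Its preimage is a conic that is smooth at x, as required.

Suppose X = G ∩ {q = 0}, where q is quadratic and G ⊂ Gr(2,5) is defined by alternating forms ω₁, ω₂. Every member of their pencil has rank 4, because a form of rank 2 would make X singular. The kernels depend quadratically on the pencil parameter, so they lie in a three-dimensional space V₃. The 2-spaces meeting V₃ form the hyperplane section defined by a form of rank 2, and this does not contain X.

Hence the 2-space U corresponding to x satisfies U ∩ V₃ = 0. For each nonzero e ∈ U, the forms ω₁(e,·) and ω₂(e,·) therefore have a three-dimensional common kernel. The 2-spaces between e and this kernel form a line of G through x. The directions c(e) of these lines trace out a twisted cubic spanning P(T_xG).

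Lift c(e) to a vector of cubic forms, and let b be the polar form of q. Since X is smooth, b(x, c(e)) is a nonzero binary cubic. It has a root e₀ over κ, because p = 2. If q(c(e₀)) = 0, the corresponding line lies in X. Otherwise

e ↦ q(c(e))·x − b(x, c(e))·c(e)

is a nonconstant curve in X sending e₀ to x.

### Genus 5

Let q_λ = Σ λ_i q_i be the net of quadrics, with polar forms b_λ. Since X is smooth, each P(rad b_λ) is disjoint from X.

We claim that the general q_λ is smooth. Suppose not. If p is odd, or if the generic radical has dimension one, there is a vector v(λ) ∈ rad b_λ over k(λ) with q_λ(v) = 0. Differentiating in λ gives q_i(v) = 0 for all i, a contradiction.

In the remaining case p = 2 and all radicals have dimension at least 3. The union of the spaces P(rad b_λ) is closed and misses X, so it has dimension at most 2. The general radical is therefore constant, and the alternating forms b_λ descend to a four-dimensional space. One of them has zero Pfaffian. Its projectivized radical has dimension at least 4 and meets X. This proves the claim.

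Fix a line ℓ ⊂ X and let x be the generic point. On the plane Π = ⟨ℓ, x⟩, each quadric of the net is the equation of ℓ times a linear form vanishing at x. If these forms span a space of dimension at most one, then X contains a k(X)-line through x, and we are done.

Otherwise a unique quadric q_x of the net contains Π, and x ↦ (q_x, Π) is birational onto its image. The fibre of x ↦ q_x over q lies in the space ℓ^⊥ ≅ P⁴ defined by q. This space contains no surface of X, since Pic X = ZH. So the map to the net is dominant. The planes through ℓ in a smooth q form a smooth conic. Thus X is birational to a generically smooth conic bundle, and it is separably uniruled.

## 6. Quartics

Let X = {G = 0} ⊂ P⁴ be a smooth quartic. The sequences

0 → Ω^{i−1}_X(−3) → Ω^i_{P⁴}(1)|_X → Ω^i_X(1) → 0 (i = 1, 2)

and (F2) give

(6.1) H⁰(T_X) = H⁰(Λ²T_X) = 0.

The scheme of lines on X is nonempty and has dimension at least one. For a line ℓ, projection from ℓ fibres Bl_ℓ X over P² in plane cubics. Let E be the exceptional divisor. Call ℓ *good* if the generic cubic is smooth.

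**Lemma 6.1.** *Either all but finitely many lines are good, or X has a free curve.*

*Proof.* Both H and E have fibre degree 3. By Lemma 4.4, every line is good if p ≠ 3.

Let p = 3, and suppose ℓ = {x₂ = x₃ = x₄ = 0} is not good. The singular points of the fibres then fill a divisor Z.

If Z ≠ E, then ∂₀G and ∂₁G vanish on a surface X ∩ {G′ = 0}. By degree they are multiples of G′. The forms G′, ∂₂G, ∂₃G, ∂₄G have a common zero, which is a singular point of X by Euler's formula. So Z = E.

The cubic over v ∈ P² has an equation

A_v(x₀,x₁) + r·q_v(x₀,x₁) + r²(⋯) = 0,

and E is the irreducible surface r = A_v = 0 of bidegree (3,1). The forms ∂₀A_v, ∂₁A_v and q_v vanish on E and have degree 2 in (x₀,x₁). So they are zero. This says that all second derivatives of G vanish on ℓ.

Suppose this happens for infinitely many lines. Then the second derivatives vanish on a surface of X, and hence on a hypersurface of P⁴. Every line of P⁴ meets this hypersurface. So the restriction of G to every line lies in the span of s⁴, s³t, st³, t⁴, a condition independent of coordinates. Hence the Hessian of G is zero, and G = Σ x_i λ_i³. By (F7) we may take

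G = x₄³x₀ − x₃³x₄ + x₁⁴ − x₀³x₃ + x₃³x₀ − x₂⁴.

This quartic contains the curve f = (1, t, t³, t⁴, t⁶). The bundle f\*T_X is a quotient of the kernel of

(1, t³, t⁹, t¹², t¹⁸): O(6)⁵ → O(24).

That kernel is O(3)² ⊕ O², so f is free. ∎

We may now fix an irreducible curve Γ parametrizing good lines. For each ℓ ∈ Γ, Section 4 applies to an open subset Y_ℓ ⊂ Bl_ℓ X. We regard D_ℓ, φ_ℓ and m_ℓ as rational maps on X.

If Z ⊂ X has codimension at least two and ℓ ⊄ Z, then the general fibre of Y_ℓ avoids Z. We use this for the locus where a saturated subsheaf of T_X is not a subbundle.

Call a dominant rational map c: P¹ × T ⇢ X a *covering family*.

**Lemma 6.2.** *Every nonconstant rational function on X is nonconstant on the general curve of some covering family.*

*Proof.* Let L consist of the h ∈ k(X) such that c\*h ∈ k(T) for every covering family. This field is algebraically closed in k(X). It has transcendence degree at most 2, because X is uniruled. It is stable under every φ_ℓ\*, because φ_ℓ∘c is again a covering family.

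Suppose L ≠ k. The annihilator ℱ ⊂ T_X of dL then has rank 1 or 2. Choose ℓ ∈ Γ such that ℱ is a subbundle at the generic point of ℓ.

The tangent bundle of Y_ℓ has fibre degree zero. By Lemma 4.2, so does the annihilator of dL in it. That annihilator maps generically isomorphically to the pullback of ℱ. Hence det ℱ = O(j) with j ≥ 0, contrary to (6.1). ∎

**Proposition 6.3.** *X has a free curve.*

*Proof.* *Choice of the fibrations.* By Lemma 6.2, there is a covering family along which some m_ℓ is nonconstant. Taking different values at two given points is an open condition on ℓ. After shrinking Γ, this one family therefore works for all ℓ ∈ Γ.

On the generic fibre of Y_ℓ, let V_ℓ be the maximal destabilizing subbundle of the pullback of T_X. It is semistable of positive degree, so it is ample by (F6). Shrink the base so that V_ℓ extends to a subbundle that is ample on every fibre.

Let ℱ ⊂ T_X be the saturated subsheaf generically spanned by all the V_ℓ. Choose a finite set I ⊂ Γ such that the V_ℓ with ℓ ∈ I already span it. Enlarge I to contain a line ℓ₀ at whose generic point ℱ is a subbundle. Shrink the base of Y_{ℓ₀} so that ℱ is a subbundle along every fibre. If ℱ had rank one, it would have positive degree, contrary to (6.1). So its rank is at least 2.

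Choose a dense open U ⊂ X that avoids the lines of I and lies in Y_ℓ for every ℓ ∈ I. We also require that on U each ND_ℓ is nonzero and these V_ℓ generate ℱ.

*Minimal curves.* Let 𝒞 be the set of maps f: P¹ → X meeting U such that m_ℓ∘f is nonconstant for all ℓ ∈ I. Our covering family shows that 𝒞 is nonempty. Call f ∈ 𝒞 *minimal* if dim W(f) is as small as possible.

Let f be minimal and ℓ ∈ I. Lemma 4.1 gives an admissible curve with f₀ = f. Membership in 𝒞 is witnessed by the values at finitely many points of P¹. So Proposition 3.1 gives infinitely many f_{nQ} ∈ 𝒞 with dim W(f_{nQ}) ≤ dim W(f).

These curves are therefore minimal too, and every element of W(f) has the form ξ(0) with ξ ∈ Ξ. Such a ξ annihilates the pullback of V_ℓ, because that bundle is ample. As ℓ ∈ I was arbitrary, *W(f) annihilates ℱ for every minimal f.*

*Conclusion.* Suppose that f is minimal and W(f) ≠ 0. Then ℱ has rank 2, and its annihilator is a line bundle O(j) ⊂ Ω_X. Apply the construction with ℓ₀, and choose a nonzero ξ ∈ Ξ with ξ(0) ∈ W(f).

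For infinitely many n, the curve f_{nQ} is minimal and ξ(nQ) ∈ W(f_{nQ}). So ξ annihilates α\*ℱ at infinitely many points of A, and hence everywhere. It is therefore a nonzero section of α\*O(j). This forces j ≥ 0, contrary to (F2). Hence every minimal f is free. ∎

## 7. Sextic double solids

Let X be defined by G = w² + aw + f, where a and f are forms of degrees 3 and 6 in x₀, …, x₃. Let π: X → P³ be the projection and σ the involution w ↦ −w − a.

By (2.1), ∂_wG is nonzero. It defines a divisor R ∈ |3H|. On R, the derivatives ∂₀G, …, ∂₃G have no common zero. They define a finite morphism

γ: R → (P³)^∨, γ\*O(1) = O_R(5).

By Euler's formula, the plane γ(x) contains π(x). For every plane Π, the singular scheme of π⁻¹(Π) is γ⁻¹(Π).

The next lemma is an analogue of results on Gauss maps by Kleiman–Piene and Noma [KP, No]. The use of Frobenius pullbacks follows Noma.

**Lemma 7.1.** *If x is general in a component of R, then x is the only singular point of π⁻¹(γ(x)).*

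*Proof.* Otherwise there are a normal projective surface Z and distinct finite maps x₁, x₂: Z → R with γx₁ = γx₂. The ample classes H_i = x_i\*H are numerically equivalent. Since π is injective on R, we have πx₁ ≠ πx₂.

Let 𝒯 be the kernel of dG: (πx₁)\*T_{P³} → O(6H₁). It has rank 2 and determinant O(−2H₁). The second point of the plane gives a nonzero map O(H₁ − H₂) → 𝒯. Equivalently, it gives a nonzero map M → 𝒯^∨, where M = O(3H₁ − H₂) is ample.

Pull back the sequence

0 → O(−6H₁) → (πx₁)\*Ω_{P³} → 𝒯^∨ → 0

by the q-th power Frobenius. For large q, H¹(Z, M^{−q}(−6qH₁)) = 0 by the Enriques–Severi–Zariski lemma. The map from M^q therefore lifts to the middle term. But that term embeds in O(−qH₁)⁴, a contradiction. ∎

A *line* on X is a curve of H-degree one. Lines whose normal bundle has H¹ = 0 move in families of dimension one. So a general point of a component of R lies on no such line that is not contained in R.

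Fix a general point x of a component R₀ of R. Put Π = γ(x) and S = π⁻¹(Π). In affine coordinates centred at x, the surface S is

w² + (a₁ + a₂ + a₃)w + (f₂ + ⋯ + f₆) = 0,

where a_i and f_i are forms of degree i in y, z.

Let S₁ be the blowup of S at x. Its exceptional divisor is the conic E = {w² + a₁w + f₂ = 0}, and E² = −2. Projection to (y:z) defines ρ: S₁ → P¹, with fibre class Φ = H − E. Its fibres are the curves of arithmetic genus one

w² + (a₁ + a₂r + a₃r²)w + (f₂ + f₃r + ⋯ + f₆r⁴) = 0.

Put δ = a₁² − 4f₂. We use two observations.

**(a)** Let ε be the equation of S in X. There is no line ℓ ⊂ S through x, with ℓ ⊄ R, along which dε has a simple zero at x. Indeed, by Lemma 7.1, dε has no other zero on ℓ. It would present the normal bundle of ℓ as an extension of O by O(−1). That bundle has H¹ = 0, contrary to the choice of x.

**(b)** Let P, P′ be sections of a normal projective surface fibred over P¹ in curves of arithmetic genus one. We use Mumford's intersection numbers. Suppose that P − P′ is orthogonal to all fibre components and (P − P′)² ≠ 0. Then P − P′ has infinite order on the generic fibre, since otherwise a multiple would be linearly equivalent to a vertical divisor.

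Moreover, whenever P − P′ has infinite order, the generic fibre is smooth. It is regular and has a rational point, so the only alternative is a geometrically cuspidal curve, whose Pic⁰ is killed by p.

### Case 1: δ ≠ 0 for some component R₀

The conic E is reduced, so x is a singularity of type A_n for some n. The minimal resolution of S is a K3 surface.

The fibres of ρ over δ ≠ 0 are irreducible. Otherwise a component would be a line on which ∂_wG has a simple zero at x, contrary to (a).

We claim that the two points of E on the generic fibre differ by a class of infinite order.

*Suppose n = 1.* Then S₁ is smooth, and E ≅ P¹ is a separable double cover of the base. All fibres of ρ are reduced, since a fibre cannot be twice a (−2)-curve. So S′ = S₁ ×_{P¹} E is normal. The pullback of E is a sum of two sections P + P′, and

(P − P′)² = −4 − 4P·P′ < 0.

Over δ ≠ 0 the fibres of S′ are irreducible. Over δ = 0, each fibre component is the full preimage of a curve of S₁. By the projection formula it has the same intersection number with P and with P′. The claim follows from (b).

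*Suppose n ≥ 2.* Then E = P + P′ is already a sum of two sections exchanged by σ, and (P − P′)² = −2 − 4P·P′ < 0. The form δ is a square, so at most one fibre is reducible.

Suppose a positive multiple of P − P′ is linearly equivalent to a vertical divisor. Apply σ and subtract. We find that there is a reducible fibre ℓ₁ + ℓ₂, and that P − P′ is numerically a nonzero multiple of ℓ₁ − ℓ₂. Pushing forward to S gives ℓ₁ ≡ ℓ₂ ≡ H/2, so ℓ₁² = 1/2.

On the other hand, ℓ₁ is a smooth rational curve through an A_n point. Hence

ℓ₁² = −2 + ij/(i + j)

for some positive integers with i + j = n + 1. This gives (2i − 5)(2j − 5) = 25, so n is 9 or 17. The singular scheme of an A_n point has length n or n + 1. Thus γ⁻¹(Π) has length 9, 10, 17 or 18.

But R is reduced at x, since δ ≠ 0. By Lemma 7.1, this length is the degree of the purely inseparable map R₀ → γ(R₀). It is therefore a power of p dividing (5H)²·R₀, which is 50, 100 or 150. This contradiction proves the claim.

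In both cases we obtain a smooth genus one curve F over a rational function field. It has rational points P and P′ mapping to x, and P − P′ has infinite order. The map F → X is an immersion whose normal bundle has degree 2.

The differential dε maps this normal bundle onto O_F(H − P − P′) = O_F. The kernel has degree 2, so the extension splits and the normal bundle is globally generated. Thus F is admissible, and Corollary 3.2 gives a free curve.

### Case 2: p is odd and δ = 0

We may take a = 0. Then R is the smooth sextic surface f = 0, and γ is its Gauss map. The condition f₂ = 0 at a general point says that dγ = 0.

Hence O_R(5) = M^p for some line bundle M, and the ∂_i f are p-th powers of sections of M. From 150 = p²M² we get p = 5. The Picard group of a smooth surface in P³ is torsion-free [De, Théorème 1.8], so M = O_R(1). Thus f = Σ x_i λ_i⁵. By (F7), X is isomorphic to

w² = x₁⁵x₀ − x₀⁵x₃ + x₂⁶ − x₁⁵x₃ + x₃⁵x₁.

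This contains the curve (x₀, x₁, x₂, x₃, w) = (1, t³, t⁵, t¹⁵, t³⁹). The pullback of T_X is a quotient of the kernel of

(1, t¹⁵, t²⁵, t⁷⁵; t³⁹): O(15)⁴ ⊕ O(45) → O(90).

After twisting by O(−1), the image on global sections contains the monomials with exponents in

[0,14], [15,29], [25,39], [75,89], [39,83].

These intervals cover [0,89]. So the kernel is globally generated, and the curve is free.

### Case 3: p = 2 and δ = 0 for every component

Here a₁ = 0, so R = {a = 0} is nonreduced along every component.

An irreducible factor of a defines a reduced divisor on X. Otherwise that divisor would be twice a member of |H|, and the factor would be the square of a linear form. So every factor of a is repeated, and a = z³ for a linear form z.

*The singularity is a node.* The map γ factors through df: {z = 0} ≅ P² → (P³)^∨. The degree of this map onto its image divides 25. So it is separable, and it is an immersion at π(x).

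The Hessian of f at π(x) is alternating and sends the vector π(x) to df. The immersion property shows that its rank is at least 3, so it is nondegenerate. Now Π is the orthogonal of π(x), so the induced form on the tangent space of Π is nondegenerate. Thus the coefficient of yz in f₂ is nonzero.

It follows that E is a smooth conic, inseparable over the base of ρ, and that S₁ is a smooth K3 surface. As before, all fibres of ρ are reduced. They are also irreducible. The fibre z = 0 is a purely inseparable cover of a line, and (a) applies to the others.

*A rational curve in S avoiding x.* Use coordinates (s:y:z) on Π with π(x) = (1:0:0), and put g = f|_Π. Write g(s,1,0) = Σ c_i s^i. Since x is singular, c₅ = 0.

Let g_s and g_z denote the partial derivatives of g at (s,1,0). Then g_s = c₃s² + c₁. This polynomial is nonzero, because the fibre z = 0 is reduced. By Euler's formula and Lemma 7.1, g_s and g_z have no common root.

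Over the line r ↦ (s + rg_z, 1, rg_s), the surface has equation

w² + g_s³r³w + Σ_{i=0}^{6} b_i(s)r^i = 0,

where b₀ = g(s,1,0), b₁ = 0, and b₃ ≡ c₃g_z³ modulo g_s.

The polynomial β = b₃² + b₀g_s⁶ has derivative g_s⁷ ≠ 0, so it has a root s₀. We have g_s(s₀) ≠ 0. Otherwise c₃ and g_z(s₀) would both be nonzero, giving β(s₀) ≠ 0.

Set s = s₀. Replacing w by w + √b₀ removes the terms b₀ and b₃r³. Adding suitable multiples of r and r² to w then removes the terms in r² and r⁴. The equation becomes

w² + g_s³r³w + b′r⁵ + b₆r⁶ = 0,

which is a conic in r and w/r². So the preimage C ⊂ S of this line has only rational components. It avoids x.

*A point of infinite order.* Let C̃ ≅ P¹ be the normalization of a component of C. It is separable of degree e ∈ {1,2} over the base of ρ. The surface S₁ ×_{P¹} C̃ is normal and has irreducible fibres. On it, C pulls back to a sum of sections P + σP of square 2e.

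These sections meet only over z = 0. Since g_s(s₀) ≠ 0, the fibre is smooth at the meeting points, with local coordinate w. As σ(w) = w + z³, we get P·σP = 3e. Hence

(P − σP)² = −10e.

By (b), the generic fibre is smooth and has a point of infinite order. By Northcott's theorem, its rational points give maps h: P¹ → S₁ with deg h\*E arbitrarily large. For each of them, ρ∘h is separable of degree e.

*Freeness.* Let μ: S₁ → X be the natural map. The 2-form on S₁ turns dρ into a vertical vector field O(−2Φ) → T_{S₁}. This field is tangent to E, because ρ|_E is inseparable. Since μ contracts E, we obtain a map

O(E − 2Φ) → μ\*T_X.

As x is a node, dε maps μ\*T_X onto O(H − E) = O(Φ). Pulling back by h gives a surjection (μh)\*T_X → O(e).

Its kernel has rank two. It receives the vertical field and the tangent map of μh, and these are generically independent because ρ∘h is separable. So the kernel contains O(deg h\*E − 2e) ⊕ O(2). If deg h\*E ≥ 2e, the curve μh is free.

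This completes the proof that every smooth sextic double solid has a free curve.

## 8. Proof of the theorem

By Sections 5–7 and (F4), X is SRC if it has Picard number one, index one and genus at most 6.

For the remaining cases we use the following observation. If a smooth rational surface S ⊂ X has a very free curve on which O(S) has positive degree, then that curve is very free in X.

**Picard number one and r ≥ 2.** If r ≥ 3, then X is rational. If r = 2, it suffices to find a smooth member of |H|, since this is a del Pezzo surface. When H is very ample, use Bertini's theorem.

A quartic double solid is separable over P³ by (2.1). A plane has singular preimage only if it is the image of the differential at a ramification point. Such planes form a family of dimension at most 2, so a general plane has smooth preimage.

A sextic in P(1,1,1,2,3) has a Weierstrass equation over P²,

y² + a₁xy + a₃y = x³ + a₂x² + a₄x + a₆.

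Its generic fibre is regular. If it were not smooth, it would be quasi-elliptic. Then either p = 2 and a₁ = a₃ = 0, or p = 3 and, after completing the square, a₂ = a₄ = 0. The vector field ∂_y or ∂_x would contradict (2.1).

So the singular points of fibres form a set of dimension at most one. Each is singular on only one member of the net |H|. All members are smooth at the base point, because H³ = 1. Hence a general member is smooth.

In particular smooth cubic threefolds are SRC. By (F3), this also settles index one and genus at least 7.

**Picard number at least two.** By birational invariance and induction, we may assume that X is not the blowup of a Fano threefold along a smooth curve. The remaining threefolds are listed in [AT, Theorem 1.1].

Numbers 2-24, 2-32, 2-34, 2-35, 2-36, 3-27 and 3-31 are projective bundles over rational surfaces, hence rational. The others are conic bundles π: X → S, generically smooth by [MS], with the following discriminant classes Δ.

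| Number | 2-2 | 2-6 | 2-8 | 2-18 | 3-1 | 3-2 |
|---|---|---|---|---|---|---|
| S | P² | P² | P² | P² | P¹×P¹ | P¹×P¹ |
| Δ | 8 | 6 | 6 | 4 | (4,4) | (2,5) |

Number 3-2 is a member of |2ξ + (2,3)| in P(O ⊕ O(−1,−1)²), where ξ is the tautological class. Over the function field of the second P¹, its equation is

y²a(s₀,s₁) + y(b₁(s₀,s₁)v₁ + b₂(s₀,s₁)v₂) + q(v₁,v₂) = 0,

where a and q are quadratic and the b_i are linear. This is a quadric surface in (ys₀, ys₁, v₁, v₂) with a smooth plane section. By Tsen's theorem it has a smooth rational point, so X is rational.

In all the other cases K_S + Δ is ample. Embed X in a P²-bundle P(ℰ) over S, with class 𝒩 = 2ξ + M. Then Δ = 2c₁(ℰ) + 3M.

Suppose the nonsmooth locus of π contains a surface. This surface is the support of π\*Γ for a curve Γ ⊂ S. Along it, the conormal vector of X is a nowhere vanishing section of π\*Ω_S ⊗ 𝒩. Hence

0 = c₂(π\*Ω_S ⊗ 𝒩)·π\*Γ = 4(K_S + Δ)·Γ,

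a contradiction. So the nonsmooth locus has dimension at most one, and dπ has rank one along it.

Let B ⊂ S be a general line or a general curve of type (1,1). Being tangent to Im(dπ_x) at π(x) imposes two conditions on B, so π⁻¹(B) is smooth. It is a generically smooth conic bundle over P¹, hence rational. Its very free curves dominate B, so its normal bundle has positive degree on them. They are therefore very free in X. ∎
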